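\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.6cm]{geometry}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definit}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bh}{\mathbf h}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Bir}{Bir}

\title{The birational Zimmer conjecture for $\SL_n$ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

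\begin{document}
\maketitle

\begin{abstract}
Let $\cO_S$ be a ring of $S$-integers in a global function field and $\Gamma$ a subgroup of finite index in $\SL_n(\cO_S)$, $n\geq 3$. We prove that every action of $\Gamma$ by birational transformations on a variety of dimension less than $n-1$, in any characteristic, factors through a finite group, and that in dimension $n-1$ the degrees are bounded. Both bounds are optimal. We also prove the corresponding finiteness theorem for $S$-arithmetic subgroups of all simple groups of rank at least $2$ over a global function field.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The main results}\label{sec:results}

Let $p$ be a prime number, $K$ a global field of characteristic $p$, $S$ a nonempty finite set of places of $K$ and $\cO_S$ the ring of $S$-integers; the basic example is $\cO_S=\F_p[t]$. Let $X$ be an irreducible projective variety of dimension $d$ over an algebraically closed field $k$ of any characteristic, and let $\Bir(X)$ be its group of birational transformations.

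Zimmer's conjecture predicts that a lattice in a simple group of rank $r\geq 2$ has only finite actions in dimension less than $r$. For lattices in real Lie groups there are now theorems of this kind for smooth actions (\cite{BFH}), for holomorphic actions on compact K\"ahler manifolds (\cite{CZ}) and for birational actions (\cite{Des}, \cite{Can}, \cite{CX}). In particular, Cantat and Xie proved in \cite{CX} that a subgroup of finite index in $\SL_n(\Z)$ cannot act faithfully and birationally on a complex variety of dimension less than $n-1$. Their method interpolates automorphisms by flows of $p$-adic vector fields. It requires $k$ to have characteristic zero, and it does not apply to the root subgroups of $\SL_n(\F_p[t])$, which are infinite groups of exponent $p$. The aim of this paper is to settle the problem for $\SL_n(\cO_S)$.

We say that a subgroup of $\Bir(X)$ has \emph{bounded degrees} if the degrees of its elements with respect to a very ample divisor are bounded (see \S~\ref{sec:notation}).

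\begin{thm}\label{thm:SLn}
Let $n\geq 3$, let $\Gamma$ be a subgroup of finite index in $\SL_n(\cO_S)$ and let $\rho:\Gamma\to\Bir(X)$ be a homomorphism.
\begin{enumerate}
\item If $d<n-1$, then $\rho(\Gamma)$ is finite.
\item If $d=n-1$, then $\rho(\Gamma)$ has bounded degrees. If moreover $\rho(\Gamma)$ is infinite, then $k$ has characteristic $p$ and $X$ is rational.
\end{enumerate}
\end{thm}

Part (i) is optimal because of the projective action on $\PP^{n-1}_k$ given by an embedding $K\hookrightarrow k$. The first statement of (ii) is optimal as well:

\begin{rem}\label{rem:example}
The group $\SL_n(\F_p[t])$ acts birationally on the $n$-dimensional variety $\PP^1\times\PP^{n-1}$ over $\overline\F_p$ by $\gamma(t,v)=(t,\gamma(t)v)$. With respect to $\cO(1,1)$, an elementary matrix with entry $P\neq0$ has degree $n+\deg P$. So the degrees are unbounded, although they grow only linearly with the word length.
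\end{rem}

For other groups we have the following result.

\begin{thm}\label{thm:general}
Let $\bG$ be a connected absolutely almost simple $K$-group of $K$-rank $r\geq 2$ and let $\Gamma\subset\bG(K)$ be an $S$-arithmetic subgroup. If $d<r$, then every homomorphism $\Gamma\to\Bir(X)$ has finite image.
\end{thm}

If $\bG$ is split, $r$ is also the rank of $\bG$ over each completion of $K$. For nonsplit groups the local ranks can be larger, and we do not obtain the larger bound. In particular we prove nothing about cocompact lattices.

Some cases of these theorems follow from known results. For $d=2$ one can use the action of $\Bir(X)$ on an infinite-dimensional hyperbolic space, as in \cite{Can}. If $k$ has characteristic zero, one can regularize the action (\cite{LU}) and use that finitely generated groups of automorphisms are virtually torsion free (\cite{BL}). For automorphisms of a projective variety one can use the action on the N\'eron--Severi group. The main case is therefore $\operatorname{char}k=p$ and $d\geq3$. As far as we know it was open, even for actions by polynomial automorphisms of affine $3$-space.

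\subsection{Outline of the proofs}\label{sec:outline}

The main point is to bound the degrees on the root subgroups of $\SL_n(\F_p[t])$ when $d\leq n-1$ (Theorem \ref{thm:root}). Bounded generation then bounds the degrees on $\Gamma$, and we conclude by Weil's regularization theorem and superrigidity (\S~\ref{sec:arith}).

As in \cite{BFH}, we first prove that the growth is subexponential and then that it is bounded. There the second step uses strong property (T) and does not depend on the dimension. Remark \ref{rem:example} shows that here the second step is \emph{false} for $d=n$, so the dimension has to be used in both steps. In each of them it enters through the $d$-linear intersection form on divisor classes, about which we use only positivity and the Hodge index theorem.

For the first step, suppose that a finite subgroup of $\Bir(X)$ has bounded diameter with respect to a set of generators of degree at most $\lambda$. We prove that all its elements have degree $O(\lambda^{d-1})$, where the exponent does not depend on the diameter (Proposition \ref{prop:finite}). In the group of unitriangular matrices, entries of degree $m$ next to the diagonal produce entries of degree $(n-1)m$ in the corner. If $f(m)$ is the logarithm of the largest degree of an elementary matrix whose entry has degree at most $m$, we get
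\[f((n-1)m)\leq (d-1)f(m)+O(1).\]
Thus $f(m)=o(m)$ when $d<n$.

For the second step, we average the degree over products $uv$, where $u$ and $v$ run through large finite groups of upper and lower unitriangular matrices. We show that these averages converge as the groups grow. We pass from one average to the next by a chain of small modifications, each taking place in a finite Heisenberg group. This idea comes from the work of Lafforgue \cite{Laf} and Oppenheim \cite{Opp} on property (T), and the faster decay available for large $n$ was exploited in \cite{LdlS}. The difficulty here is that for $d>2$ there is no Hilbert space on which the whole group acts with small norms. We construct one for each Heisenberg group by averaging $d-2$ of the arguments of the intersection form (Proposition \ref{prop:average}). For a suitable parameter $\kappa$, each of these $d-2$ arguments costs a factor $p^{\kappa+1}$, whereas each of the $n-2$ pairs of roots of the Heisenberg group gains a factor $p^{-(\kappa+1)}$. The gain exceeds the cost exactly when $d<n$.

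\subsection{Notation and preliminaries}\label{sec:notation}

Let $\cN$ be the direct limit, under pullback, of the spaces of real Cartier divisors modulo numerical equivalence on all projective models of the function field $k(X)$ (see \cite{DF}). The models may be singular. The group $\Bir(X)$ acts linearly on $\cN$ by $gu=(g^{-1})^*u$ and preserves the symmetric $d$-linear intersection form $(u_1,\dots,u_d)\mapsto u_1\cdots u_d$.

We fix the class $x\in\cN$ of a very ample divisor on $X$ and put
\[\deg(g)=(gx)\cdot x^{d-1}\qquad (g\in\Bir(X)).\]
Let $\cC\subset\cN$ be the set of nonempty finite linear combinations, with positive coefficients, of the classes $gx$. These are nef classes. We use the following two facts, which hold in all characteristics (see \cite[\S~1.6]{Laz}).
\begin{itemize}
\item[(H1)] We have $(g_1x)\cdots(g_dx)\geq1$ for all $g_1,\dots,g_d\in\Bir(X)$. In particular, any product of $d$ elements of $\cC$ is positive.
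\item[(H2)] If $d\geq2$ and $z_1,\dots,z_{d-2}\in\cC$, the bilinear form $(u,v)\mapsto u\cdot v\cdot z_1\cdots z_{d-2}$ on $\cN$ is not positive definite on any plane.
\end{itemize}
The first is a case of the Khovanskii--Teissier inequality. The second is the Hodge index theorem on a complete intersection surface when the $z_i$ are ample and rational, and follows in general by passing to the limit.

For $u,v\in\cN$ we write $u\leq v$ if $u\cdot z_1\cdots z_{d-1}\leq v\cdot z_1\cdots z_{d-1}$ for all $z_i\in\cC$. This relation is transitive and $\Bir(X)$-invariant.

When a homomorphism from a group $G$ to $\Bir(X)$ has been fixed, we omit it from the notation. A \emph{measure} on $G$ is a finitely supported probability measure, viewed as an element of $\R[G]$. Measures act on $\cN$, and we extend $\deg$ linearly to them. If $U$ is a finite subgroup, $\ve_U$ denotes the uniform measure on $U$. Note that $\ve_U\ve_{U'}$ is the uniform measure on the set $UU'$.

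\section{Inequalities for mixed degrees}\label{sec:mixed}

We prove two estimates for finite groups of birational transformations. In this section we assume $d\geq2$.

\subsection{Consequences of the Hodge index theorem}

We derive from (H1) and (H2) the inequalities that will be needed.

\begin{lem}\label{lem:hodge}
Let $z_1,\dots,z_{d-2},w\in\cC$ and put $\langle u,v\rangle=u\cdot v\cdot z_1\cdots z_{d-2}$. The formula
\begin{equation}\label{eq:seminorm}
|u|^2=\frac{2\langle u,w\rangle^2}{\langle w,w\rangle}-\langle u,u\rangle
\end{equation}
defines a Euclidean seminorm on $\cN$. Moreover:
\begin{enumerate}
\item $|\langle u,v\rangle|\leq|u|\,|v|$ for $u,v\in\cN$;
\item $\langle u,u\rangle\langle w,w\rangle\leq\langle u,w\rangle^2$ for $u\in\cN$;
\item $\langle u,v\rangle\langle w,w\rangle\leq2\langle u,w\rangle\langle v,w\rangle$ for $u,v\in\cC$.
\end{enumerate}
\end{lem}

\begin{proof}
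By (H1) and (H2) the form is negative semidefinite on $w^\perp$. If $u=cw+u_0$ with $u_0\in w^\perp$, then $|u|^2=c^2\langle w,w\rangle-\langle u_0,u_0\rangle$. This gives the first assertion and (ii), and (i) follows from the Cauchy--Schwarz inequality. Part (iii) follows from (i), since $\langle u,u\rangle$ and $\langle v,v\rangle$ are positive.
\end{proof}

The next lemma is Siu's inequality (\cite[Thm.~2.2.15]{Laz}) with a weaker constant.

\begin{lem}\label{lem:siu}
For $u,w\in\cC$ we have $u\leq 2^{d-1}\dfrac{u\cdot w^{d-1}}{w^d}\,w$.
\end{lem}

\begin{proof}
Let $z_1,\dots,z_{d-1}\in\cC$. For $0\leq i\leq d-1$ put $a_i=u\cdot z_1\cdots z_i\cdot w^{d-1-i}$ and $b_i=z_1\cdots z_i\cdot w^{d-i}$. Lemma \ref{lem:hodge}(iii), applied to $u$, $z_i$ and the form defined by $z_1\cdots z_{i-1}\cdot w^{d-1-i}$, gives $a_ib_{i-1}\leq2a_{i-1}b_i$. Hence $a_{d-1}/b_{d-1}\leq2^{d-1}a_0/b_0$.
\end{proof}

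For $g\in\Bir(X)$ let $\|g\|$ be the smallest real number $c$ such that $gx\leq cx$. It exists by Lemma \ref{lem:siu}. We have $\|gh\|\leq\|g\|\,\|h\|$ and
\begin{equation}\label{eq:mixed-bound}
(g_1x)\cdots(g_dx)\leq\|g_1\|\cdots\|g_d\|\,x^d,
\end{equation}
so in particular $\|g\|\geq1$. Since $\deg(g^{-1})=x\cdot(gx)^{d-1}$, Lemma \ref{lem:siu} also gives
\begin{equation}\label{eq:norm-deg}
\frac{\deg(g)}{x^d}\leq\|g\|\leq2^{d-1}\frac{\deg(g)}{x^d},\qquad \|g^{-1}\|\leq2^{d-1}\|g\|^{d-1}.
\end{equation}

The following lemma is an explicit instance of the exchange property of Lorentzian polynomials (\cite{BH}).

\begin{lem}\label{lem:exchange}
Let $u,y,z_1,\dots,z_{d-1}\in\cC$, write $Z=z_1\cdots z_{d-1}$ and let $1\leq j\leq d-1$. Then
\[(u\cdot Z)(y^j\cdot x^{d-j})\leq4^{d-1}\Big((y\cdot Z)(u\cdot y^{j-1}\cdot x^{d-j})+(x\cdot Z)(u\cdot y^j\cdot x^{d-j-1})\Big).\]
\end{lem}

\begin{proof}
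Put $n_i=u\cdot y^i\cdot x^{d-1-i}$ for $0\leq i\leq d-1$, and let $\tau=n_j/n_{j-1}$ and $w=y+\tau x$. The sequence $n_i\tau^{d-1-i}$ is positive and log-concave by Lemma \ref{lem:hodge}(ii). It takes the same value at $i=j-1$ and $i=j$, so this value is its maximum. Hence $u\cdot w^{d-1}\leq2^{d-1}n_{j-1}\tau^{d-j}$. On the other hand $w^d\geq\tau^{d-j}\,y^j\cdot x^{d-j}$. By Lemma \ref{lem:siu},
\[(u\cdot Z)(y^j\cdot x^{d-j})\leq4^{d-1}n_{j-1}\,(y\cdot Z+\tau\,x\cdot Z).\qedhere\]
\end{proof}

\subsection{Degrees in a finite group}

We bound the degrees in a finite group in terms of the degrees of its generators.

\begin{prop}\label{prop:finite}
For each $L\geq1$ there is a constant $C=C(d,L)$ with the following property. Let $N$ be a finite group acting birationally on $X$, and let $\Sigma\subset N$ be a subset such that each element of $N$ is a product of at most $L$ elements of $\Sigma$. If $\lambda\geq1$ and $\|s\|\leq\lambda$ for all $s\in\Sigma$, then $\|g\|\leq C\lambda^{d-1}$ for all $g\in N$.
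\end{prop}

\begin{proof}
Put $c_0=2^{d-1}$, $c_1=4^{d-1}$, $y=\ve_Nx$ and $m_j=y^j\cdot x^{d-j}$. As $y$ is $N$-invariant, $(gx)\cdot y^{d-1}$ does not depend on $g\in N$, so it equals its average $y^d$. Therefore $m_{d-1}=m_d$, and Lemma \ref{lem:siu} gives
\begin{equation}\label{eq:gx-y}
gx\leq c_0y\qquad(g\in N).
\end{equation}

Fix $1\leq j\leq d-1$ and put
\[\theta_j=\frac{m_{j-1}m_{j+1}}{m_j^2},\qquad \phi(g)=\frac{(gx)\cdot y^{j-1}\cdot x^{d-j}}{m_j}\quad(g\in N).\]
The average of $\phi$ over $N$ is $1$. By \eqref{eq:gx-y} we have $m_j\leq c_0m_{j+1}$, hence $\phi(1)=m_{j-1}/m_j\leq c_0\theta_j$.

Let $g\in N$ and $s\in\Sigma$. We apply Lemma \ref{lem:exchange} with $u=gx$ and $Z=y^{j-1}\cdot(s^{-1}x)^{d-j}$. Translating by $s$, we find
\[u\cdot Z=\phi(sg)m_j,\qquad y\cdot Z=m_j,\qquad x\cdot Z=(sx)\cdot y^{j-1}\cdot x^{d-j}\leq\lambda m_{j-1}.\]
Moreover $u\cdot y^j\cdot x^{d-j-1}\leq c_0m_{j+1}$ by \eqref{eq:gx-y}. After division by $m_j^2$ the lemma gives
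\[\phi(sg)\leq c_1\big(\phi(g)+c_0\lambda\theta_j\big).\]
By induction on the word length, $\phi(g)\leq c_2\lambda\theta_j$ for all $g\in N$, where $c_2=(2c_1)^Lc_0$. Averaging over $N$, we get $\theta_j^{-1}\leq c_2\lambda$.

It follows that
\[\frac{m_1}{m_0}=\frac{m_d}{m_{d-1}}\prod_{j=1}^{d-1}\theta_j^{-1}\leq(c_2\lambda)^{d-1}.\]
By Lemma \ref{lem:siu} we have $y\leq c_0(m_1/m_0)x$. With \eqref{eq:gx-y} this gives $\|g\|\leq c_0^2(c_2\lambda)^{d-1}$.
\end{proof}

\subsection{Averaging over a finite group}

We show that two measures which are close in all unitary representations, and whose densities are not too large, give nearly the same degrees.

\begin{prop}\label{prop:average}
Let $H$ be a finite group acting birationally on $X$. Let $\mu_0,\mu_1$ be measures on $H$, let $y,z\in\cC$, and let $D,\eta,M>0$. Assume that:
\begin{enumerate}
\item $\mu_i(h)\leq D/|H|$ for all $h\in H$ and $i=0,1$;
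\item $\mu_0-\mu_1$ has operator norm at most $\eta$ in every unitary representation of $H$;
\item every product of $d$ elements of the set $Hy\cup\{z\}$ lies in $[1,M]$.
\end{enumerate}
Then
\[\big|(\mu_0y-\mu_1y)\cdot z^{d-1}\big|\leq8M^3\big(\eta^2D^{d-2}\big)^{2^{-d}}.\]
\end{prop}

\begin{proof}
Put $\alpha_i=\mu_iy$ and $\delta=\alpha_0-\alpha_1$. Condition (iii) extends to the convex hull of $Hy\cup\{z\}$. For $0\leq j\leq d-1$ let
\[A_j=\max\big\{|\delta\cdot z^j\cdot\gamma_1\cdots\gamma_{d-1-j}| : \gamma_i\in\{\alpha_0,\alpha_1\}\big\}.\]
Then $A_j\leq M$, and we have to bound $A_{d-1}$.

\textbf{Step 1.} We show that $A_0\leq2M^2\eta D^{(d-2)/2}$.

For $\bh=(h_1,\dots,h_{d-2})\in H^{d-2}$ put $\langle u,v\rangle_\bh=u\cdot v\cdot(h_1y)\cdots(h_{d-2}y)$. Let $|\cdot|_\bh$ be the seminorm \eqref{eq:seminorm} attached to this form and to $w=\ve_Hy$. Since $w$ is $H$-invariant, $|gu|_{g\bh}=|u|_\bh$ for $g\in H$. Hence
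\[Q(u)=|H|^{-(d-2)}\sum_{\bh}|u|_\bh^2\]
is an $H$-invariant positive semidefinite quadratic form. By (iii), any $u$ in the convex hull of $Hy$ satisfies $|u|_\bh^2\leq2M^2$. We apply (ii) to the complexification of the span of $Hy$ modulo the kernel of $Q$, and obtain $Q(\delta)\leq\eta^2Q(y)\leq2M^2\eta^2$.

Now let $\gamma_1,\dots,\gamma_{d-1}\in\{\alpha_0,\alpha_1\}$. Expanding the first $d-2$ of them, we get
\[\delta\cdot\gamma_1\cdots\gamma_{d-1}=\sum_\bh\mu(\bh)\langle\delta,\gamma_{d-1}\rangle_\bh,\]
where $\mu$ is a measure on $H^{d-2}$ with $\mu(\bh)\leq(D/|H|)^{d-2}$ by (i). By Lemma \ref{lem:hodge}(i) and the Cauchy--Schwarz inequality, the absolute value of this sum is at most
\[\sqrt2M\Big(\sum_\bh\mu(\bh)|\delta|_\bh^2\Big)^{1/2}\leq\sqrt2M\big(D^{d-2}Q(\delta)\big)^{1/2}\leq2M^2\eta D^{(d-2)/2}.\]

\textbf{Step 2.} We show that $A_{j+1}^2\leq8M^3A_j$ for $0\leq j\leq d-2$.

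We have $A_{j+1}=|\langle\delta,z\rangle|$ for a form $\langle u,v\rangle=u\cdot v\cdot z^j\cdot\gamma_1\cdots\gamma_{d-2-j}$ with $\gamma_i\in\{\alpha_0,\alpha_1\}$. Consider the seminorm \eqref{eq:seminorm} attached to this form and to $w=\alpha_0$. We have $|\langle\delta,\alpha_i\rangle|\leq A_j$ for $i=0,1$, so $|\langle\delta,\delta\rangle|\leq2A_j$. Thus $|\delta|^2\leq2A_j^2+2A_j\leq4MA_j$, while $|z|^2\leq2M^2$. The claim follows from Lemma \ref{lem:hodge}(i).

Finally put $B_j=A_j/(8M^3)$. The two steps give $B_0\leq(\eta^2D^{d-2})^{1/2}$ and $B_{j+1}\leq B_j^{1/2}$, which proves the proposition.
\end{proof}

\section{Bounded degrees on root subgroups}\label{sec:root}

We bound the degrees of elementary matrices over $\F_p[t]$ when $d\leq n-1$.

\subsection{The theorem}

We fix some notation and state the result of this section.

Fix $n\geq3$ and a nonzero polynomial $\Delta\in\F_p[t]$, of degree $e$. For an integer $m$ let
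\[V_m=\{P\in\Delta\F_p[t] : \deg P\leq m\},\]
so that $V_aV_b\subset V_{a+b}$. For $i\neq j$ let $u_{ij}(P)$ be the elementary matrix with $(i,j)$-entry $P$, and put $U_{ij}(m)=u_{ij}(V_m)$. Let $\Lambda\subset\SL_n(\F_p[t])$ be the subgroup generated by all the $U_{ij}(m)$. It is stable under transposition. Recall that
\begin{equation}\label{eq:comm}
[u_{il}(P),u_{lj}(Q)]=u_{ij}(PQ)\quad\text{for distinct } i,l,j,
\end{equation}
and that $u_{ij}(P)$ commutes with $u_{i'j'}(Q)$ if $j\neq i'$ and $i\neq j'$.

\begin{thm}\label{thm:root}
Assume that $2\leq d\leq n-1$. For any homomorphism $\Lambda\to\Bir(X)$, the degrees of the elements $u_{12}(P)$, $P\in\Delta\F_p[t]$, are bounded.
\end{thm}

The proof is completed in \S~\ref{sec:proof-root}. In the rest of this section we assume $2\leq d\leq n-1$ and fix a homomorphism $\Lambda\to\Bir(X)$. We put
\[f(m)=\max\{\log\|u\| : u\in U_{ij}(m),\ i\neq j\}.\]

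\subsection{Subexponential growth}

We apply Proposition \ref{prop:finite} to groups of unitriangular matrices.

\begin{prop}\label{prop:subexp}
We have $f(m)/m\to0$ as $m\to\infty$.
\end{prop}

\begin{proof}
Let $m>e$. For $s\geq1$ put $J_s=\Delta^s\F_p[t]\cap V_{sm}$. As $J_sJ_{s'}\subset J_{s+s'}$, the upper unitriangular matrices with $(i,j)$-entry in $J_{j-i}$ for all $i<j$ form a finite subgroup $N$ of $\Lambda$. Let $\Sigma$ be the union of the $U_{i,i+1}(m)$.

Any element of $J_s$ can be written as $\sum_{i=0}^{s-1}\Delta^st^{i(m-e)}Q_i$ with $\deg Q_i\leq m-e$. The $i$-th term equals $(\Delta Q_i)(\Delta t^{m-e})^i\Delta^{s-1-i}$, which is a product of $s$ elements of $V_m$. So by \eqref{eq:comm} each elementary matrix in $N$ is a product of at most $n$ iterated commutators, of length at most $n$, in elements of $\Sigma$. Each element of $N$ is a product of at most $n^2$ elementary matrices in $N$. Hence Proposition \ref{prop:finite} applies, with $L$ depending only on $n$ and $\lambda=\exp f(m)$.

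By division by $\Delta^{n-1}$ we have $V_{(n-1)m}=J_{n-1}+V_{(n-1)e}$. Therefore $\log\|u\|\leq(d-1)f(m)+C$ for all $u\in U_{1n}((n-1)m)$, with $C\geq0$ independent of $m$. The same argument applies to any ordering of the indices, so
\[f((n-1)m)\leq(d-1)f(m)+C.\]
By induction $f((n-1)^sm)\leq(d-1)^s(f(m)+sC)$. As $d-1<n-1$ and $f$ is nondecreasing, the result follows.
\end{proof}

\subsection{Heisenberg subgroups}

We define the modifications of measures used in the proof, and estimate their effect on the degree.

\begin{definit}\label{def:datum}
A \emph{Heisenberg datum} consists of two distinct indices $h,j$, integers $\kappa\geq0$ and $c$, and, for each index $l\notin\{h,j\}$:
\begin{enumerate}
\item integers $a_l,a'_l\geq\kappa+e$ with $a_l+a'_l=c+\kappa$;
\item a labelling of one of the groups $U_{hl}(a_l)$, $U_{lj}(a'_l)$ as \emph{left} and of the other as \emph{right}.
\end{enumerate}
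\end{definit}

Given such a datum, let $A$ be the product of the left groups and $B$ the product of the right groups. Groups attached to different indices $l$ commute, so $A$ and $B$ are abelian groups. Put
\[Z_0=U_{hj}(c-1)\ \subset\ Z_1=U_{hj}(c)\ \subset\ Z=U_{hj}(c+\kappa).\]
By \eqref{eq:comm}, $H=AZB$ is a group, $Z$ is central in $H$, and multiplication $A\times Z\times B\to H$ is bijective. We define two measures on $H$:
\[\mu_0=\ve_A\ve_{Z_0}\ve_B,\qquad\mu_1=\ve_A\ve_{Z_1}\ve_B.\]

\begin{lem}\label{lem:heis}
These measures satisfy conditions (i) and (ii) of Proposition \ref{prop:average} with $D=p^{\kappa+1}$ and $\eta^2=p^{-(\kappa+1)(n-2)}$.
\end{lem}

\begin{proof}
The measure $\mu_i$ is uniform on $AZ_iB$. Since $c\geq\kappa+2e$, we have $[Z:Z_0]=p^{\kappa+1}$. This gives (i).

For (ii) it is enough to consider an irreducible unitary representation. Then $Z$ acts by a character $\chi$. Write $\chi(u_{hj}(P))=\zeta^{\varphi(P)}$, where $\zeta$ is a primitive $p$-th root of unity and $\varphi:V_{c+\kappa}\to\F_p$ is linear. The operator $\ve_{Z_0}-\ve_{Z_1}$ is zero unless $\varphi$ vanishes on $V_{c-1}$ but not on $V_c$. Assume that we are in this case. Then $\mu_0-\mu_1$ acts as $\ve_A\ve_B$.

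For $i\geq e$ let $P_i=\Delta t^{i-e}$, which has degree $i$. We have $\varphi(P_iP_{i'})=0$ if $i+i'<c$ and $\varphi(P_iP_{i'})\neq0$ if $i+i'=c$. For each $l$, the square matrix
\[\big(\varphi(P_iP_{i'})\big),\qquad a_l-\kappa\leq i\leq a_l,\quad a'_l-\kappa\leq i'\leq a'_l,\]
is therefore zero above the antidiagonal and nonzero on it, so it has rank $\kappa+1$. Consequently the pairing $(a,b)\mapsto\chi([a,b])$ on $A\times B$ has rank at least $(\kappa+1)(n-2)$. In other words, its left kernel $A_0$ has index at least $\eta^{-2}$ in $A$.

Let $v$ be a $B$-invariant vector. For $a\in A$ the vector $av$ is an eigenvector of $B$, and different cosets $aA_0$ give different characters. So $\ve_Av$ is the average of $[A:A_0]$ pairwise orthogonal vectors, each of norm at most that of $v$. Hence $\ve_A\ve_B$ has norm at most $[A:A_0]^{-1/2}\leq\eta$.
\end{proof}

For $m\geq1$ let $\Omega_m$ be the set of products of at most $n^2$ elements of $\bigcup_{i\neq j}U_{ij}(n^2m)$. It is stable under inversion and transposition.

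\begin{definit}\label{def:move}
Two measures on $\Lambda$ \emph{differ by an $m$-move} if they are, in some order, $\nu\mu_0\nu'$ and $\nu\mu_1\nu'$, where $\nu,\nu'$ are measures supported on $\Omega_m$ and $\mu_0,\mu_1$ come from a Heisenberg datum with $\kappa=\lfloor m/n\rfloor$ and $c+\kappa\leq n^2m$.
\end{definit}

Transposition preserves this relation: it exchanges $h$ with $j$, and left with right.

\begin{lem}\label{lem:move}
There is $\xi>0$ such that, for all sufficiently large $m$, the degrees of two measures which differ by an $m$-move differ by at most $\exp(-\xi m)$.
\end{lem}

\begin{proof}
With $y=\nu'x$ we have
\[\deg(\nu\mu_0\nu')-\deg(\nu\mu_1\nu')=\sum_g\nu(g)\,(\mu_0y-\mu_1y)\cdot(g^{-1}x)^{d-1}.\]
Since $H\subset\Omega_m$, the classes in $Hy$ and the classes $z=g^{-1}x$ occurring in the sum all lie in the convex hull of $\Omega_m\Omega_mx$. By (H1) and \eqref{eq:mixed-bound}, condition (iii) of Proposition \ref{prop:average} holds with
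\[M=x^d\exp\big(2dn^2f(n^2m)\big).\]
By Lemma \ref{lem:heis} and the assumption $d\leq n-1$,
\[\eta^2D^{d-2}=p^{-(\kappa+1)(n-d)}\leq p^{-m/n}.\]
So the difference of the degrees is at most $8M^3p^{-m/(2^dn)}$ in absolute value. We conclude because $\log M=o(m)$ by Proposition \ref{prop:subexp}.
\end{proof}

\subsection{Proof of the theorem}\label{sec:proof-root}

We connect averages over larger and larger unitriangular groups by chains of moves, and deduce Theorem \ref{thm:root}.

A family of integers $\ba=(a_{ij})_{i\neq j}$ is called \emph{$m$-admissible} if
\begin{equation}\label{eq:adm}
|i-j|\,m\leq a_{ij}\leq|i-j|\,(m+1)\quad\text{for all } i\neq j,
\end{equation}
and $a_{il}+a_{lj}\leq a_{ij}$ whenever $l$ lies strictly between $i$ and $j$. In this case the upper (resp.\ lower) unitriangular matrices whose off-diagonal entries lie in the corresponding spaces $V_{a_{ij}}$ form a finite subgroup $N^+(\ba)$ (resp.\ $N^-(\ba)$) of $\Lambda$. We put
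\[\omega(\ba)=\ve_{N^+(\ba)}\ve_{N^-(\ba)}.\]

\begin{prop}\label{prop:chain}
Let $m\geq\max\{n^2,3e\}$. Let $\ba,\ba'$ be $m$-admissible, where $\ba'$ is obtained from $\ba$ by adding $1$ to a single entry $a_{ij}$. Then $\omega(\ba)$ and $\omega(\ba')$ are connected by a chain of at most $5nm$ $m$-moves.
\end{prop}

\begin{proof}
Transposition sends $\omega(\ba)$ to $\omega((a_{ji})_{i\neq j})$, so we may assume $i<j$. Write $N^\pm=N^\pm(\ba)$, $\kappa=\lfloor m/n\rfloor$ and $\sigma=\kappa+n$. Our assumption on $m$ gives
\begin{equation}\label{eq:sigma}
(n-1)\sigma\leq2m,\qquad \kappa+2e\leq m.
\end{equation}
We consider families of integers $\bb=(b_l)_{i\leq l<j}$ such that
\[a_{ij}\leq b_i\leq a_{ij}+1,\qquad a_{lj}\leq b_l\leq a_{lj}+(l-i)\sigma\quad(i<l<j).\]
We say that $b_l$ is \emph{minimal} (resp.\ \emph{maximal}) if it equals its lower (resp.\ upper) bound. Let $W(\bb)$ be the abelian group $\prod_{i\leq l<j}U_{lj}(b_l)$, and put
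\[\omega_\bb=\ve_{N^+}\ve_{W(\bb)}\ve_{N^-}.\]
If all the $b_l$ are minimal, then $\omega_\bb=\omega(\ba)$. If $b_i$ is maximal and the others are minimal, then $N^+W(\bb)=N^+(\ba')$, because $N^+$ has index $p$ in $N^+(\ba')$ and does not contain $W(\bb)$. In that case $\omega_\bb=\omega(\ba')$.

\textbf{Step 1.} Suppose that $\bb,\bb'$ differ only at one index $h$, with $b_h=c-1$ and $b'_h=c$, and that $b_l$ is maximal for all $l>h$. We show that $\omega_\bb$ and $\omega_{\bb'}$ differ by an $m$-move.

Write $W(\bb)=W_{<}\,U_{hj}(b_h)\,W_{>}$, where $W_<$ and $W_>$ are the products over $l<h$ and $l>h$ respectively. Put $\nu=\ve_{N^+}\ve_{W_<}$ and $\nu'=\ve_{W_>}\ve_{N^-}$. By \eqref{eq:adm} and \eqref{eq:sigma} these measures are supported on $\Omega_m$, and
\begin{equation}\label{eq:two}
\omega_\bb=\nu\,\ve_{U_{hj}(c-1)}\,\nu',\qquad\omega_{\bb'}=\nu\,\ve_{U_{hj}(c)}\,\nu'.
\end{equation}
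For each $l\notin\{h,j\}$ consider the following two groups:
\[\begin{array}{c|c|c}
&\text{left}&\text{right}\\ \hline
l<h&U_{lj}(a_{lj})&U_{hl}(a_{hl})\\
h<l<j&U_{hl}(a_{hl})&U_{lj}(b_l)\\
l>j&U_{hl}(a_{hl})&U_{lj}(a_{lj})
\end{array}\]
Each left group is contained in $N^+$ and commutes with $W_<$, so $\nu$ is invariant under right multiplication by it. Each right group is either contained in $W_>$, or contained in $N^-$ and commutes with $W_>$. So $\nu'$ is invariant under left multiplication by it.

We claim that in each row the sum of the two levels is at least $c+\kappa$, where the \emph{level} of $U_{i'j'}(a)$ is $a$. By \eqref{eq:adm} we have $c\leq(j-h)m+(n-1)+(h-i)\sigma+1$, hence
\[c+\kappa\leq(j-h)m+(h-i+1)\sigma\leq(j-h)m+2m.\]
If $h<l<j$, then $b_l$ is maximal and the sum of the levels is at least $(j-h)m+(l-i)\sigma$. If $l<h$ or $l>j$, it is at least $(|h-l|+|l-j|)m\geq(j-h)m+2m$. This proves the claim. We also see that $c+\kappa\leq n^2m$.

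All the levels in the table are at least $m\geq\kappa+e$, and $c+\kappa\geq m+\kappa\geq2(\kappa+e)$ by \eqref{eq:sigma}. So in each row we can lower the two levels, keeping them at least $\kappa+e$, until their sum is exactly $c+\kappa$. This gives a Heisenberg datum with $\nu\ve_A=\nu$ and $\ve_B\nu'=\nu'$. By \eqref{eq:two} we obtain $\omega_\bb=\nu\mu_0\nu'$ and $\omega_{\bb'}=\nu\mu_1\nu'$.

\textbf{Step 2.} We construct the chain.

Start with all the $b_l$ minimal. Raise $b_{j-1}$ one unit at a time until it is maximal, and then do the same with $b_{j-2},\dots,b_{i+1},b_i$, in this order. Next lower $b_{i+1}$ one unit at a time until it is minimal, and then do the same with $b_{i+2},\dots,b_{j-1}$. Whenever $b_h$ changes, all the $b_l$ with $l>h$ are maximal, so each change is an $m$-move by Step 1. At the end $b_i$ is maximal and the other entries are minimal. By \eqref{eq:sigma} the number of changes is at most $1+2n\cdot2m\leq5nm$.
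\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:root}]
Let $\ba_m=(|i-j|\,m)_{i\neq j}$. We pass from $\ba_m$ to $\ba_{m+1}$ by raising one entry after another, one unit at a time, in order of decreasing $|i-j|$. This takes at most $n^3$ steps.

All the intermediate families are $m$-admissible. Indeed, let $l$ lie strictly between $i$ and $j$. If $a_{il}$ or $a_{lj}$ has been changed, then $a_{ij}$ has already reached its final value $|i-j|(m+1)$. Otherwise $a_{il}+a_{lj}=|i-j|m$. In both cases $a_{il}+a_{lj}\leq a_{ij}$.

By Proposition \ref{prop:chain} and Lemma \ref{lem:move}, for large $m$ we have
\[|\deg\omega(\ba_{m+1})-\deg\omega(\ba_m)|\leq5n^4m\exp(-\xi m).\]
The right-hand side is summable, so $\deg\omega(\ba_m)\leq C$ for a constant $C$ independent of $m$.

Fix $m$ and write $N^\pm=N^\pm(\ba_m)$. There is $v\in N^-$ such that the average of $\deg(uv)$ over $u\in N^+$ is at most $C$. The set $T=\{u\in N^+:\deg(uv)\leq3C\}$ then contains more than half of $N^+$. Hence any $g\in N^+$ is of the form $u_1u_2^{-1}=(u_1v)(u_2v)^{-1}$ with $u_1,u_2\in T$. By \eqref{eq:norm-deg}, $\|g\|$ is bounded independently of $g$ and $m$. As $U_{12}(m)\subset N^+$, the theorem follows.
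\end{proof}

\section{Actions of arithmetic groups}\label{sec:arith}

We deduce Theorems \ref{thm:SLn} and \ref{thm:general} from Theorem \ref{thm:root}.

\subsection{Preliminaries}

We state the results from the literature which are used in this section.

\begin{thm}[Bounded generation, \cite{KPV}; see \cite{Nic} for $\SL_n$ over polynomial rings]\label{thm:BG}
Let $\bG$ be a simply connected Chevalley group whose root system is irreducible of rank at least $2$. There is an integer $L$ such that each element of $\bG(\cO_S)$ is a product of at most $L$ root elements $u_\alpha(a)$, $a\in\cO_S$.
\end{thm}

\begin{thm}[{\cite[Ch.~VIII]{Mar}, \cite{Ven}}]\label{thm:margulis}
Let $\bG$ and $\Gamma$ be as in Theorem \ref{thm:general}.
\begin{enumerate}
\item Every infinite normal subgroup of $\Gamma$ has finite index, and $\Gamma$ has finite abelianization.
\item Let $\bH$ be a connected simple adjoint group over $k$. If there is a homomorphism $\Gamma\to\bH(k)$ with Zariski dense image, then there are an embedding $K\hookrightarrow k$ and an isogeny $\bG\times_Kk\to\bH$.
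\end{enumerate}
\end{thm}

\begin{thm}[Weil's regularization theorem, \cite{Wei}; see also \cite{CX}, \cite{RUvS}]\label{thm:weil}
Let $\Gamma'\subset\Bir(X)$ be a subgroup with bounded degrees. There are a variety $Y$ birational to $X$ and a smooth algebraic group $\bH$ acting on $Y$ such that $\bH(k)\to\Bir(Y)\cong\Bir(X)$ is injective and its image contains $\Gamma'$.
\end{thm}

\subsection{Bounded degrees}

We extend the bound of Theorem \ref{thm:root} from one root subgroup to the whole group.

\begin{prop}\label{prop:bounded}
Let $\bG$ be a simply connected Chevalley group with irreducible root system $\Phi$, not of type $G_2$. Assume that $\Phi$ contains a closed subsystem of type $A_{n-1}$ with $2\leq d\leq n-1$. Let $\Gamma$ be a subgroup of finite index in $\bG(\cO_S)$ and $\rho:\Gamma\to\Bir(X)$ a homomorphism. Then $\rho(\Gamma)$ has bounded degrees.
\end{prop}

\begin{proof}
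Put $G=\bG(\cO_S)$. As $\|\cdot\|$ is submultiplicative, we may shrink $\Gamma$ and assume that it is normal in $G$. We call a subset $E\subset G$ \emph{small} if, for all $\tau,\tau'\in G$, the degrees are bounded on $\rho(\Gamma\cap\tau E\tau')$. We have to show that $G$ is small.

Finite sets are small, and so are subsets and conjugates of small sets. The product of two small sets $E,E'$ is small. To see this, let $\Theta$ be a set of representatives for $\Gamma\backslash G$. If $g\in E$, $g'\in E'$ and $\tau gg'\tau'\in\Gamma$, choose $\theta\in\Theta$ with $\tau g\theta^{-1}\in\Gamma$. Then $\theta g'\tau'\in\Gamma$ as well, and both factors have bounded degree.

By Noether normalization we can choose $t\in\cO_S$ such that $\cO_S$ is a finite module over the polynomial ring $\F_p[t]$.

\textbf{Step 1.} We show that $u_\alpha(\F_p[t])$ is small for each root $\alpha$ of the subsystem $A_{n-1}$.

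The subsystem gives a homomorphism $\iota:\SL_n(\cO_S)\to G$ sending elementary matrices to the corresponding root elements, up to sign. The group $\iota^{-1}(\Gamma)$ is normal of finite index. By \eqref{eq:comm} and conjugation by signed permutation matrices, the set of $P\in\F_p[t]$ with $u_{ij}(P)\in\iota^{-1}(\Gamma)$ is a nonzero ideal $(\Delta)$ which does not depend on $(i,j)$. So $\iota(\Lambda)\subset\Gamma$, with $\Lambda$ as in \S~\ref{sec:root}.

Let $E=\iota(u_{12}(\Delta\F_p[t]))$. The set $\Gamma\cap\tau E\tau'$ is empty unless $\tau\tau'\in\Gamma$, in which case it equals $(\tau E\tau^{-1})\tau\tau'$. Theorem \ref{thm:root}, applied to $g\mapsto\rho(\tau\iota(g)\tau^{-1})$, shows that $E$ is small. Since $E$ has finite index in $\iota(u_{12}(\F_p[t]))$, the latter group and its conjugates are small.

\textbf{Step 2.} We show that $u_\alpha(\cO_S)$ is small for every $\alpha\in\Phi$.

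For fixed $b\in\cO_S$, the identity $u_{13}(bP)=[u_{12}(b),u_{23}(P)]$ shows that $\iota(u_{13}(b\F_p[t]))$ is small. Letting $b$ run through a finite set of generators of the module $\cO_S$, we see that $\iota(u_{13}(\cO_S))$ is small. Conjugating by representatives of the Weyl group, we get the claim for all roots of one length.

If there are two root lengths, then $\Phi$ contains a long root $\alpha$ and a short root $\beta$ spanning a subsystem of type $B_2$, with
\[[u_\alpha(a),u_\beta(b)]=u_{\alpha+\beta}(\pm ab)\,u_{\alpha+2\beta}(\pm ab^2).\]
Here $\alpha+\beta$ is short and $\alpha+2\beta$ is long. If the claim holds for long roots, we take $b=1$ and obtain it for $\alpha+\beta$. If it holds for short roots, then $\{u_{\alpha+2\beta}(\pm ab^2):b\in\cO_S\}$ is small for each fixed $a$. It then suffices to find $a_1,\dots,a_s$ such that each element of $\cO_S$ has the form $\sum_ia_ib_i^2$. For $p$ odd we take $1$ and $-1$. For $p=2$ we take generators of $\cO_S$ as a module over $\F_2[t^2]$, whose elements are squares.

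By Step 2 and Theorem \ref{thm:BG}, $G$ is a finite union of finite products of small sets. Hence it is small.
\end{proof}

\subsection{Finite image}

We treat actions with bounded degrees and finish the proofs of the main results.

\begin{lem}\label{lem:algebraic}
Let $\bG$, $\Gamma$ and $r$ be as in Theorem \ref{thm:general}, with no assumption on $d$. Let $\rho:\Gamma\to\Bir(X)$ be a homomorphism whose image is infinite and has bounded degrees. Then $k$ has characteristic $p$ and $d\geq r$. If $d=r$, then $X$ is rational.
\end{lem}

\begin{proof}
Let $\bH$ and $Y$ be as in Theorem \ref{thm:weil}. After shrinking $\bH$ and passing to a subgroup of finite index in $\Gamma$, we may assume that $\bH$ is connected and nontrivial and that $\rho(\Gamma)$ is Zariski dense in it. By Theorem \ref{thm:margulis}(i), $\bH$ has no nontrivial commutative quotient. So it is affine by Chevalley's structure theorem, and it is not solvable. It therefore has a simple adjoint quotient. By Theorem \ref{thm:margulis}(ii), $k$ has characteristic $p$ and this quotient has rank at least $r$. Thus $\bH$ contains a torus $\mathbf T$ of dimension $r$.

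By Sumihiro's theorem (\cite{Sum}) the normal locus of $Y$ contains a nonempty $\mathbf T$-stable affine open subset $Y_0$. No subtorus of positive dimension acts trivially on $Y_0$. So there are $r$ eigenfunctions in $k[Y_0]$ whose characters are linearly independent. Distinct monomials in these functions have distinct characters, so the functions are algebraically independent and $d\geq r$. A point at which none of them vanishes has finite stabilizer. If $d=r$, its orbit is open in $Y_0$. This orbit is a quotient of $\mathbf T$, hence a torus, and $X$ is rational.
\end{proof}

In the following two proofs we may assume $d\geq1$. Note that if $d=1$, then $\deg$ is constant on $\Bir(X)$.

\begin{proof}[Proof of Theorem \ref{thm:SLn}]
Assume $d\leq n-1$. Then $\rho(\Gamma)$ has bounded degrees: this is clear if $d=1$ and is Proposition \ref{prop:bounded} if $d\geq2$. The remaining assertions follow from Lemma \ref{lem:algebraic} with $r=n-1$.
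\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Assume first that $\bG$ is split and simply connected. We may suppose that $\Gamma\subset\bG(\cO_S)$. If $d\geq2$, then $r\geq3$ and the root system contains a closed subsystem of type $A_{r-1}$. Indeed, we can remove a vertex from the Dynkin diagram, except in type $F_4$, where we use $A_3$ inside the system $D_4$ of long roots. As $d\leq r-1$, Proposition \ref{prop:bounded} applies with $n=r$. So the degrees are bounded in all cases, and the image is finite by Lemma \ref{lem:algebraic}.

In general, by \cite[Thm.~7.2]{BT} there are a split simply connected almost simple $K$-group $\bG_0$ of rank $r$ and a $K$-homomorphism $\psi:\bG_0\to\bG$ with finite kernel. The group $\Gamma_0=\psi^{-1}(\Gamma)\cap\bG_0(\cO_S)$ has finite index in $\bG_0(\cO_S)$ (\cite[Lemma~I.3.1.1]{Mar}). By the first case, the infinite group $\psi(\Gamma_0)$ has finite image in $\Bir(X)$. The kernel of $\Gamma\to\Bir(X)$ is thus infinite, and it has finite index by Theorem \ref{thm:margulis}(i).
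\end{proof}

\end{document}
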